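# Sharp Radon and Brascamp–Lieb inequalities on flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every invariant Brascamp–Lieb inequality on the flag manifolds of a real semisimple Lie group holds with constant one. In particular, the Radon transform between any two Grassmannians is a contraction at its critical exponents, and we find all its extremizers. This gives the sharp constant conjectured by Rubin for the $j$-plane to $k$-plane transform. It also gives the sharp endpoint inequality for the Radon transform of functions of matrix argument, and sharp Hardy–Littlewood–Sobolev and Fourier restriction inequalities in higher rank. The proof uses no rearrangement. It is a maximum principle for Poisson integrals on the symmetric space.

## 1. Introduction

### Previous results

Ournycheva and Rubin [OR] set out to extend the theory of the $k$-plane transform to matrix spaces. They determined when the matrix transform exists on $L^p$ and how to invert it. We address the corresponding sharp $L^p$–$L^q$ theory.

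Their transform is an affine chart of the following operator. For $0<j<l<N$, let $\mathrm{Gr}_j$ be the Grassmannian of $j$-dimensional subspaces of $\mathbb R^N$, and put
$$Ru(F)=\int_{E\subset F}u(E)\,dE,\qquad u:\mathrm{Gr}_j\to\mathbb C,\quad F\in \mathrm{Gr}_l .$$
Throughout, compact homogeneous spaces carry their invariant probability measures.

Following Oberlin–Stein [OS] and Christ [C1], Drury [Dru] obtained the boundedness of $R:L^{N/l}\to L^{N/j}$, with an unspecified constant. Gressman [Gre] has a general local criterion for such bounds, also without sharp constants.

The sharp constant and the extremizers were known for $j=1$, and hence, by duality, for $l=N-1$. The geometric form is due to Busemann–Straus and Grinberg [BS, Gri]. The analytic form was conjectured by Baernstein–Loss [BL] and proved by Christ, Drouot and Flock [C2, Dro, Fl]. These proofs use symmetrization and the integrality of $N/j$.

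Rubin [R, §2.2 and §3.1] conjectured that the norm is one for all $j,l$. To my knowledge this was open whenever $1<j<l<N-1$.

### The main theorem

Let $G$ be a connected noncompact real semisimple Lie group with finite centre. Fix an Iwasawa decomposition $G=KAU$, and let $\Pi$ be the set of simple restricted roots.

For $S\subset\Pi$, let $P_S$ be the standard parabolic subgroup whose nilradical consists of the positive roots involving at least one element of $S$. Let $\rho_S$ be half the sum of these roots, with multiplicities. Write $X_S=G/P_S$, with $K$-invariant probability measure $\sigma$. Thus $X_\Pi$ is the full flag manifold. If $T\subset S$, we regard functions on $X_T$ as functions on $X_S$.

**Theorem 1.** (a) *Let $S_1,\dots,S_n\subset S$ and $c_1,\dots,c_n>0$ satisfy*
$$\sum_i c_i\rho_{S_i}=\rho_S. \tag{1}$$
*Then, for all nonnegative $f_i\in L^1(X_{S_i})$,*
$$\int_{X_S}\prod_i f_i^{c_i}\,d\sigma\le\prod_i\Big(\int_{X_{S_i}}f_i\,d\sigma\Big)^{c_i}. \tag{2}$$

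(b) *Take $S=\Pi$, one function on each $X_{\{\alpha\}}$, and arbitrary exponents $c_\alpha\ge0$. The following are equivalent:*

1. *Inequality (2) holds up to a finite constant.*
2. *Inequality (2) holds as written.*
3. *The vector $\rho_\Pi-\sum_\alpha c_\alpha\rho_{\{\alpha\}}$ is a nonnegative combination of simple roots.*

Condition (1) says exactly that (2) is $G$-invariant when the $f_i$ transform as densities. No finiteness hypothesis is needed.

For flags of dimensions $0=d_0<d_1<\dots<d_{n+1}=N$ over $\mathbb R$, $\mathbb C$ or $\mathbb H$, condition (1) gives $c_i=(d_{i+1}-d_{i-1})/N$. For a uniformly random complete flag this reads
$$\mathbb E\prod_{i=1}^{N-1}|u_i(V_i)|\le\prod_{i=1}^{N-1}\|u_i\|_{N/2}.$$
For $G=SO_0(2,n)$ with $n\geq3$, condition (1) is $c_1ne_1+c_2(n-1)(e_1+e_2)=ne_1+(n-2)e_2$. So the light-ray transform on compactified $n$-dimensional Minkowski space is a contraction from $L^{n/2}$ to $L^{n-1}$.

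### Grassmannians and matrices

Let $|g|_E$ denote the factor by which a linear map $g$ multiplies volume on a subspace $E$.

**Theorem 2.** *For all $0<j<l<N$,*
$$\|Ru\|_{L^{N/j}(\mathrm{Gr}_l)}\le\|u\|_{L^{N/l}(\mathrm{Gr}_j)}.$$
*Equality holds if and only if $u(E)=c\,|g|_E^{-l}$ almost everywhere, with $c\in\mathbb C$ and $g\in SL_N(\mathbb R)$.*

*For $1\le p,q\le\infty$, the operator $R:L^p\to L^q$ is bounded exactly when $(1/p,1/q)$ lies in the convex hull of $(0,0)$, $(0,1)$, $(1,1)$ and $(l/N,j/N)$. Its norm is then one.*

Now let $M_{n,m}$ be the space of real $n\times m$ matrices, and let a prime denote transposition. For $0<k<n$, an orthonormal frame $\xi\in V_{n,n-k}$ and $t\in M_{n-k,m}$, the transform of [OR] is
$$\hat f(\xi,t)=\int_{\{x\in M_{n,m}:\ \xi'x=t\}}f .$$
We use the measure $d_*\xi\,dt$, where $d_*\xi$ has mass one. With $\Gamma_m$ the Siegel gamma function, put
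$$z_a=\pi^{am/2}\,\frac{\Gamma_m(m/2)}{\Gamma_m((a+m)/2)}.$$

**Theorem 3.** *For $p=(n+m)/(k+m)$ and $q=(n+m)/m$,*
$$\|\hat f\|_q\le\big(z_k^{\,n}z_n^{-k}\big)^{1/(n+m)}\|f\|_p .$$
*Equality holds exactly for*
$$f(x)=c\,\det\big(B+(x-x_0)'A(x-x_0)\big)^{-(k+m)/2},$$
*where $x_0\in M_{n,m}$ and $A,B$ are positive definite of sizes $n$ and $m$.*

*If $n=m$, define a measure on the matrices of rank at most $a$ by $\int\varphi\,d\nu_a=\int_{V_{m,a}}\int_{M_{a,m}}\varphi(v\omega)\,d\omega\,d_*v$. Let $\mathcal Ff(y)=\int e^{i\operatorname{tr}y'x}f(x)\,dx$. Then, with $p=2m/(m+k)$,*
$$\|f*\nu_k\|_{p'}\le z_kz_m^{-k/m}\|f\|_p,\qquad 
\int|\mathcal Ff|^2\,d\nu_{m-k}\le(2\pi)^{m(m-k)}z_kz_m^{-k/m}\|f\|_p^2, \tag{3}$$
*and both constants are sharp.*

The measures $\nu_k$ are, up to normalization, the zeta distributions of integral order in [OR, Chapter 3]. Thus (3) consists of a sharp Hardy–Littlewood–Sobolev inequality for matrix Riesz kernels and a sharp restriction theorem for determinantal varieties.

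Lieb's inequality [L] and its Heisenberg analogue [FL] give the sharp norms of intertwining operators for groups of real rank one. Our last result is an analogue in arbitrary rank. For complete flags $x=(V_i)$ and $y=(W_i)$ in $\mathbb R^N$, let $\delta_i(x,y)$ be the absolute determinant of orthonormal bases of $V_i$ and $W_{N-i}$ placed side by side. For $s>0$ define
$$A_sf(x)=\kappa_s\int\prod_{i=1}^{N-1}\delta_i(x,y)^{s-1}f(y)\,d\sigma(y),$$
with $\kappa_s$ chosen so that $A_s1=1$.

**Theorem 4.** *If $N\ge3$ and $0<s\le 1/(N-1)$, then $\|A_sf\|_{2/(1-s)}\le\|f\|_{2/(1+s)}$, with equality for constants.*

We do not classify the equality cases in Theorems 1 and 4, and we do not treat $s>1/(N-1)$.

### Method

We prove the entropy inequality dual to (2), in the sense of [CC]. We maximize a subcritical entropy functional, penalized by a fractional seminorm, and vary the maximizer by $G$ in two ways. Moving it as a measure shows that its barycentre is small. Moving it as a function produces harmonic functions on $G/K$, while the seminorm becomes strictly superharmonic. A continuity argument then forces the maximizer to be nearly constant.

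Centring a maximizer before taking a second variation goes back to Hersch and to Frank–Lieb [FL]. Hang–Wang [HW] obtained the centring from subcriticality. Our second variation was suggested by Eldan's stochastic localization, and the penalty by Le Page's contraction of Hölder norms under random matrix products.

## 2. Poisson kernels

We use the standard structure theory in [K, Chapters V and VII]. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and identify $\mathfrak a^*$ with $\mathfrak a\subset\mathfrak p$ by the Killing form. Define $H(g)\in\mathfrak a$ by $g\in Ke^{H(g)}U$. The Jacobian of $g$ on $(X_S,\sigma)$ is
$$J_S(g,kP_S)=e^{-2\langle\rho_S,H(gk)\rangle}.$$
Hence (1) means that $J_S=\prod_iJ_{S_i}^{c_i}$.

The Poisson kernel is $\mathcal P_S(g,x)=J_S(g^{-1},x)$. It satisfies
$$\int\varphi(gx)\,d\sigma(x)=\int\varphi(x)\,\mathcal P_S(g,x)\,d\sigma(x). \tag{4}$$

For a smooth function $h$ on $G$, let $\nabla h$ and $\Delta h$ be the gradient and Laplacian at $0$ of the function $Z\mapsto h(e^Z)$ on $\mathfrak p$. Then
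$$\nabla\mathcal P_S(\cdot,kP_S)=\Phi_S(kP_S):=2\operatorname{Ad}(k)\rho_S,\qquad \Delta\mathcal P_S(\cdot,x)=0. \tag{5}$$
The first identity follows by differentiating $H$. For the second, $\Delta\mathcal P_S(\cdot,x)$ is independent of $x$ by $K$-invariance, and its integral in $x$ is $\Delta1=0$.

Consequently, for every $\varphi\in L^1(X_S)$, the function of $g$ in (4) is smooth and is annihilated by $\Delta$.

## 3. A superharmonic seminorm

Fix $\alpha\in\Pi$, and put $\hat\alpha=\Pi\setminus\{\alpha\}$ and $K_\alpha=K\cap P_{\hat\alpha}$. Let $o$ be the base point of $X_\Pi$. The fibre of $X_\Pi\to X_{\hat\alpha}$ through $o$ is $K_\alpha o$. It is the boundary of a rank-one symmetric space on which $P_{\hat\alpha}$ acts by isometries.

Normalize this space to have maximal sectional curvature $-1$. Let $d_\alpha$ be the visual metric [Bo] based at the point fixed by $K_\alpha$, and transport it to all fibres by $K$. Put $Q_\alpha=\dim\mathfrak g_\alpha+2\dim\mathfrak g_{2\alpha}$. We use three standard facts about rank-one boundaries.

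* A ball of radius $\tau\le1$ has fibre measure comparable to $\tau^{Q_\alpha}$.
* $C^{-1}\operatorname{dist}\le d_\alpha\le C\operatorname{dist}^{1/2}$, where $\operatorname{dist}$ is a Riemannian distance.
* If $j_\alpha=J_\Pi/J_{\hat\alpha}$ is the Jacobian along the fibres, then
$$d_\alpha(gx,gy)^{2Q_\alpha}=j_\alpha(g,x)\,j_\alpha(g,y)\,d_\alpha(x,y)^{2Q_\alpha}. \tag{6}$$

For $SL_N(\mathbb R)$, the only group needed for Theorems 2–4, these facts are elementary. The fibres are projective lines, $Q_\alpha=1$, and $d_\alpha$ is the sine of the angle.

Let $\lambda_\alpha$ be the law of two independent uniform points of a uniformly chosen fibre. For $\varphi\in L^1(X_\Pi)$ define
$$[\varphi]=\sum_{\alpha\in\Pi}\int\frac{|\varphi(x)-\varphi(y)|}{d_\alpha(x,y)^{Q_\alpha+1/2}}\,d\lambda_\alpha(x,y).$$
By Fatou's lemma, this seminorm is lower semicontinuous on $L^1$. Since $d_\alpha^{1/2-Q_\alpha}$ is integrable along fibres, it is finite on smooth functions, and
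$$[h\varphi]\le\|h\|_\infty[\varphi]+C\operatorname{Lip}(h)\|\varphi\|_1. \tag{7}$$

**Lemma 5.** *There is $\eta>0$ with the following property. If $[\varphi]<\infty$, then $g\mapsto[\varphi\circ g]$ is smooth and*
$$\Delta[\varphi\circ g]\le-\eta[\varphi].$$
*Also, $[\varphi\circ e^Z]\le(1+C|Z|)[\varphi]$ for $Z\in\mathfrak p$ with $|Z|\le1$.*

*Proof.* The Jacobian of $g$ with respect to $\lambda_\alpha$ is $J_{\hat\alpha}(g,x)j_\alpha(g,x)j_\alpha(g,y)$. Change variables and use (6). Then $[\varphi\circ g]$ is obtained by inserting into the $\alpha$-th integral defining $[\varphi]$ the weight
$$w_\alpha=\mathcal P_{\hat\alpha}(g,x)^{1-2\gamma}\,\mathcal P_\Pi(g,x)^{\gamma}\,\mathcal P_\Pi(g,y)^{\gamma},\qquad \gamma=\frac12-\frac1{4Q_\alpha}\in\Big(0,\frac12\Big).$$
This weight is smooth in $(g,x,y)$ and equals $1$ at $g=e$. This proves smoothness and the last assertion.

Suppose that $h_a(e)=1$, $\Delta h_a=0$, $t_a\geq0$ and $\sum t_a=1$. Then
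$$\Delta\prod_a h_a^{t_a}=\Big|\sum_at_a\nabla h_a\Big|^2-\sum_at_a|\nabla h_a|^2=-\sum_{a<b}t_at_b|\nabla h_a-\nabla h_b|^2 .$$
Apply this to $w_\alpha$, keeping only the term from its first two factors. Since $2\rho_\Pi-2\rho_{\hat\alpha}=Q_\alpha\alpha$, equation (5) gives
$$\Delta w_\alpha\le-\gamma(1-2\gamma)Q_\alpha^2|\alpha|^2 .$$
Integrate and sum over $\alpha$. ∎

**Lemma 6.** *There is $r>1$ such that $\|\varphi-\int\varphi\|_r\le C[\varphi]$. Sets on which $\|\varphi\|_1+[\varphi]$ is bounded are precompact in $L^r$.*

*Proof.* Lift $\varphi$ to $K$ and put $\omega(k)=\int_K|\varphi(xk)-\varphi(x)|\,dx$. Then $\omega$ is subadditive and $\omega(k^{-1})=\omega(k)$. For $k\in K_\alpha$ write $|k|_\alpha=d_\alpha(o,ko)$. The $\alpha$-th term of $[\varphi]$ is
$$\int_{K_\alpha}\omega(k)\,|k|_\alpha^{-Q_\alpha-1/2}\,dk .$$
Let $\tau=|k|_\alpha>0$. Average the inequality $\omega(k)\le\omega(kh)+\omega(h)$ over $|h|_\alpha\le\tau$. This gives
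$$\omega(k)\le C\tau^{-Q_\alpha}\int_{|h|_\alpha\le2\tau}\omega(h)\,dh\le C\tau^{1/2}[\varphi].$$
If $\tau=0$, then $\omega(k)=0$. Hence $\omega(e^Y)\le C|Y|^{1/4}[\varphi]$ for all $Y$ in the Lie algebra $\mathfrak k_\alpha$ of $K_\alpha$.

The algebras $\mathfrak k_\alpha$ generate $\mathfrak k$. Indeed, let $\vartheta$ be the Cartan involution. They contain the centralizer of $\mathfrak a$ in $\mathfrak k$ and the spaces $(1+\vartheta)\mathfrak g_\alpha$. The simple root spaces generate the Lie algebra of $U$, and
$$[Y+\vartheta Y,\,Y'+\vartheta Y']=(1+\vartheta)[Y,Y']+(1+\vartheta)[\vartheta Y,Y'].$$
Induction on height therefore produces $(1+\vartheta)\mathfrak g_\beta$ for every positive root $\beta$.

Write $|k|$ for the Riemannian distance from $e$ in $K$. We use the quantitative Chow theorem [M, Chapter 2]: for some integer $b$, every $k$ near $e$ is a product of boundedly many elements $e^Y$, with $Y\in\bigcup_\alpha\mathfrak k_\alpha$ and $|Y|\le C|k|^{1/b}$. Since $K$ is compact and connected, subadditivity gives
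$$\omega(k)\le C|k|^{\kappa}[\varphi]\quad\text{for all }k\in K,\qquad\kappa=1/(4b).$$

Assume that $\int\varphi=0$. Then $\|\varphi\|_1\le\int_K\omega\le C[\varphi]$. Let $\varphi_n$ be a smooth mollification of $\varphi$ by right translations at scale $2^{-n}$. We have
$$\|\varphi-\varphi_n\|_1\le C2^{-n\kappa}[\varphi],\qquad\|\varphi_n\|_\infty\le C2^{n\dim K}[\varphi].$$
For $r>1$ close to $1$, interpolation gives $\|\varphi_{n+1}-\varphi_n\|_r\le C2^{-n\kappa/2}[\varphi]$. Summing proves the inequality. Precompactness follows because each mollification is a compact operator from $L^1$ to $L^r$. ∎

## 4. Proof of Theorem 1

Assume (1), and put $c=\sum_ic_i$. Let $\mathcal D$ be the set of probability densities $\mu$ on $X_S$ with $[\mu]<\infty$. Write $\mu_i$ for the marginal density on $X_{S_i}$, and put $D(\mu)=\int\mu\log\mu\,d\sigma$. Jensen's inequality and Lemma 6 give
$$0\le D(\mu_i)\le D(\mu)\le\frac r{r-1}\log\|\mu\|_r\le C_0\log(2+[\mu]). \tag{8}$$
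Our goal is the entropy inequality
$$\sum_ic_iD(\mu_i)\le D(\mu)\qquad(\mu\in\mathcal D). \tag{9}$$

For $0\le\theta\le1$ and $\delta>0$, define
$$B_\theta(\mu)=\theta\sum_ic_iD(\mu_i)-D(\mu),\qquad\Lambda(\delta)=\sup_{\mu\in\mathcal D}\big(B_\theta(\mu)-\delta[\mu]\big).$$
The supremum is attained. Indeed, by (8) a maximizing sequence has bounded seminorm, so a subsequence converges in $L^r$. The entropies are continuous under this convergence, and the seminorm is lower semicontinuous.

**Lemma 7.** *If $\theta<1$, every maximizer $\mu$ satisfies*
$$[\mu]\le\frac{C\,\delta}{(1-\theta)^2}\,(1+[\mu])^2,$$
*where $C$ is independent of $\theta$ and $\delta$.*

*Proof.* Let $v=\int\Phi_S\,\mu\,d\sigma\in\mathfrak p$.

*Step 1: move $\mu$ as a measure.* The push-forward $g_*\mu$ has density $(\mu\circ g^{-1})\mathcal P_S(g,\cdot)$, and its marginals are $g_*\mu_i$. A change of variables gives
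$$D(g_*\mu)=D(\mu)-\int\mu\log J_S(g,\cdot)\,d\sigma,$$
and likewise for each marginal. By (1),
$$B_\theta(g_*\mu)=B_\theta(\mu)+(1-\theta)\int\mu\log J_S(g,\cdot)\,d\sigma .$$
Take $g=e^{-tZ}$ with $Z\in\mathfrak p$, $|Z|=1$ and $t\downarrow0$. By (5), the last integral is $t\langle v,Z\rangle+O(t^2)$. By (7) and Lemma 5,
$$[g_*\mu]\le[\mu]+Ct(1+[\mu]).$$
Maximality of $\mu$ now yields
$$(1-\theta)|v|\le C\delta(1+[\mu]). \tag{10}$$

*Step 2: move $\mu$ as a function.* Put
$$L=\theta\sum_ic_i\,\mu\log\mu_i-\mu\log\mu,$$
with $L=0$ where $\mu=0$. This function is integrable, since $\int\mu|\log\mu_i|=\int\mu_i|\log\mu_i|<\infty$. Define
$$h(g)=\int\mu\circ g,\qquad h_i(g)=\int\mu_i\circ g,\qquad b(g)=\int L\circ g .$$
By Section 2, these functions are smooth and are annihilated by $\Delta$. Also $h(e)=h_i(e)=1$ and $\nabla h=v$.

The density $\nu=(\mu\circ g)/h(g)$ belongs to $\mathcal D$, and
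$$D(\nu)=\frac1h\int(\mu\log\mu)\circ g-\log h .$$
The relative entropy of its marginal $\nu_i$ with respect to the probability density $(\mu_i\circ g)/h_i(g)$ is nonnegative. Hence
$$D(\nu_i)\ge\frac1h\int(\mu\log\mu_i)\circ g-\log h_i .$$
Insert these relations into $B_\theta(\nu)-\delta[\nu]\le\Lambda(\delta)$ and multiply by $h$. We obtain
$$\Psi(g):=b+h\log h-\theta\sum_ic_i\,h\log h_i-\delta[\mu\circ g]-\Lambda(\delta)h\le0 .$$
Equality holds at $g=e$, so $\Delta\Psi\le0$. On the other hand,
$$\Delta(h\log h)=|v|^2,\qquad\Delta(h\log h_i)=2\langle v,\nabla h_i\rangle-|\nabla h_i|^2\le|v|^2 .$$
Together with Lemma 5, this gives
$$0\ge\Delta\Psi\ge-c|v|^2+\delta\eta[\mu].$$
Combining this with (10) proves the lemma. ∎

**Proof of (9).** Call $\theta\in[0,1]$ *good* if $B_\theta\le0$ on $\mathcal D$. The good values form a closed interval $[0,\theta_0]$. Suppose that $\theta_0<1$.

For $\theta_0<\theta<(1+\theta_0)/2$, Lemma 7 gives $[\mu]\le C_1\delta(1+[\mu])^2$ for every maximizer, with a single constant $C_1$. Fix such a $\theta$ so close to $\theta_0$ that
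$$\varepsilon:=(\theta-\theta_0)\,c\,C_0\le\frac1{4C_1}.$$
Since $\theta_0$ is good, (8) gives $B_\theta(\mu)\le\varepsilon\log(2+[\mu])$ on $\mathcal D$. Therefore
$$0\le\Lambda(\delta)\le\varepsilon\log(1/\delta)+O(1)\qquad(\delta\to0). \tag{11}$$

Let $\delta_n=2^{-n}$. Choose a maximizer $\mu^{(n)}$ for $\delta_n$, and put $T_n=[\mu^{(n)}]$. Using $\mu^{(n)}$ as a competitor for $\delta_{n+1}$ gives
$$\Lambda(\delta_{n+1})\ge\Lambda(\delta_n)+\tfrac12\delta_nT_n .$$
Sum these inequalities and compare with (11). The result is
$$\liminf_n\delta_nT_n\le2\varepsilon\log2<2\varepsilon .$$
So $\delta_n(1+T_n)\le2\varepsilon$ along a subsequence. Along it, Lemma 7 gives
$$T_n\le2C_1\varepsilon(1+T_n)\le\tfrac12(1+T_n),$$
whence $T_n\le1$. Applying Lemma 7 again gives $T_n\le4C_1\delta_n\to0$.

By Lemma 6, $\mu^{(n)}\to1$ in $L^r$ along the subsequence, and so $\Lambda(\delta_n)\to0$. For every $\mu\in\mathcal D$ we conclude that
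$$B_\theta(\mu)\le\Lambda(\delta_n)+\delta_n[\mu]\longrightarrow0 .$$
Thus $\theta$ is good, a contradiction. Hence $\theta_0=1$, which is (9). ∎

**Proof of Theorem 1(a).** First let the $f_i$ be smooth, positive and of integral one. Put $I=\int\prod f_i^{c_i}$ and $\mu=I^{-1}\prod f_i^{c_i}\in\mathcal D$. Nonnegativity of relative entropy and (9) give
$$\log I=\sum_ic_i\int\mu_i\log f_i-D(\mu)\le\sum_ic_iD(\mu_i)-D(\mu)\le0 .$$
The general case follows by homogeneity, approximation in $L^1$ and almost everywhere, and Fatou's lemma. ∎

**Proof of Theorem 1(b).** Write
$$\Theta=\rho_\Pi-\sum_\alpha c_\alpha\rho_{\{\alpha\}}=\sum_{\beta\in\Pi}t_\beta\,\beta .$$
Clearly condition 2 implies condition 1.

Assume condition 1, with constant $C$. Take $f_\alpha=\mathcal P_{\{\alpha\}}(g,\cdot)$ and apply Jensen's inequality with respect to the density $\mathcal P_\Pi(g,\cdot)$. This gives
$$\log C\ge-2\int_K\langle\Theta,H(gk)\rangle\,dk .$$
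Let $g=e^{tZ}$ with $Z\in\mathfrak a$ dominant. Conjugation by $e^{tZ}$, $t\geq0$, keeps each element of the opposite unipotent group bounded. So $H(e^{tZ}k)=tZ+O_k(1)$ for $k$ in the open Bruhat cell, which has full measure. Also $|H(e^{tZ}k)|\le t|Z|$. Dividing by $t$ and letting $t\to\infty$ gives $\langle\Theta,Z\rangle\ge0$. Hence all $t_\beta\ge0$, which is condition 3.

It remains to deduce condition 2 from condition 3. The inequalities $c_\alpha\ge0$ and $t_\beta\ge0$ define a compact polytope. By Hölder's inequality it suffices to prove (2) at a vertex. Let $T=\{\alpha:c_\alpha>0\}$ there.

Recall that $\rho_{T'}$ is orthogonal to $\Pi\setminus T'$ for every $T'\subset\Pi$. For $\beta\notin T$ we therefore have $\langle\Theta,\beta\rangle=\langle\rho_\Pi,\beta\rangle>0$. Distinct simple roots have nonpositive inner products, so $t_\beta>0$. At a vertex at least $|\Pi|$ constraints are active, and hence $t_\beta=0$ for all $\beta\in T$.

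The vector
$$\rho_T-\sum_\alpha c_\alpha\rho_{\{\alpha\}}=\Theta-(\rho_\Pi-\rho_T)$$
thus lies in the span of $\Pi\setminus T$ and is orthogonal to that span. It vanishes, and part (a) applies on $X_T$. ∎

## 5. Proof of Theorem 2

For $g\in SL_N(\mathbb R)$, the Jacobian on a Grassmannian is $|g|_E^{-N}$. The Jacobian of the map from the $j$-subspaces of $F$ to those of $gF$ is $|g|_E^{-l}|g|_F^{\,j}$. So the Jacobian on flags $E\subset F$ is $|g|_E^{-l}|g|_F^{-(N-j)}$.

Thus (1) holds with exponents $l/N$ and $(N-j)/N$. Theorem 1(a) and duality give the inequality. The description of the vertices in the proof of Theorem 1(b) gives the stated range of exponents.

We turn to equality. Put $p=N/l$ and $q=N/j$. The transformation $u^g(E)=|g|_E^{-l}u(gE)$ satisfies $R(u^g)(F)=|g|_F^{-j}Ru(gF)$, so it preserves both norms. Hence the functions $c\,|g|_E^{-l}$ are extremizers.

Conversely, suppose first that $u\ge0$ and $\|u\|_p=\|Ru\|_q=1$. Write $\pi_E$ for the orthogonal projection onto $E$.

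*Step 1: centring.* Consider
$$g\longmapsto\int\log|g|_E\;u(E)^p\,dE .$$
This function tends to $+\infty$ as $g$ leaves compact sets. To see this, take $g_n\to\infty$ and pass to a subsequence along which $\wedge^jg_n/\|\wedge^jg_n\|$ converges. The limit is nonzero, so it annihilates $\wedge^jE$ only for a null set of $E$. Therefore $\log|g_n|_E/\log\|\wedge^jg_n\|\to1$ almost everywhere. These ratios are uniformly bounded because $\det\wedge^jg_n=1$, and dominated convergence proves the claim.

Let $g_0$ be a minimum point. Differentiate along $e^{tZ}g_0$, with $Z$ symmetric and traceless, and replace $u$ by $u^{g_0^{-1}}$. We obtain
$$\int\operatorname{tr}(Z\pi_E)\,u(E)^p\,dE=0\quad\text{for all such }Z. \tag{12}$$

*Step 2: second variation.* Let $\varphi(E)=\operatorname{tr}(Z\pi_E)$. Where $Ru(F)>0$, put
$$W(F)=\frac{R(u\pi)(F)}{Ru(F)},\qquad\psi(F)=\operatorname{tr}(ZW(F)).$$
Expand $\|R(u(1+t\varphi))\|_q\le\|u(1+t\varphi)\|_p$ at $t=0$. By (12), the first-order term gives $\int\psi\,(Ru)^q=0$. The second-order term then gives
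$$(q-1)\int\psi^2(Ru)^q\le(p-1)\int\varphi^2u^p .$$
Sum over a Hilbert–Schmidt orthonormal basis of traceless symmetric matrices $Z$. The matrix $W(F)$ is symmetric, has range in $F$, and has trace $j$. So the sum is
$$(q-1)\left(\frac{j^2}l-\frac{j^2}N+\int\Big\|W(F)-\frac jl\pi_F\Big\|_{HS}^2(Ru)^q\right)\le(p-1)\Big(j-\frac{j^2}N\Big).$$
The constant terms on both sides equal $j(N-j)(N-l)/(lN)$. The integral must therefore vanish, and
$$R(u\pi)(F)=\frac jl\,Ru(F)\,\pi_F\quad\text{for almost every }F. \tag{13}$$
This holds trivially where $Ru=0$.

*Step 3: rigidity.* The $L^1$ solutions of (13) form a closed, rotation-invariant linear space. We claim that $Rv$ is constant for every solution $v$. By convolution on $SO(N)$ we may assume that $v$ is smooth. Each derivative $Yv$, $Y\in\mathfrak{so}(N)$, then also satisfies (13), and $R(Yv)=YRv$.

Fix $F$, an orthonormal basis $e_1,\dots,e_l$ of $F$, and a vector $z\perp F$. For $a\in F$ put $Y_a=za'-az'$. If $E\subset F$ and $a\perp E$, then $Y_a$ annihilates $E$, so $Y_av(E)=0$. Hence $\sum_i(Y_{e_i}v)(E)\,e_i$ lies in $E$. That is,
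$$\sum_i(Y_{e_i}v)(E)\,e_i=\sum_i(Y_{e_i}v)(E)\,\pi_Ee_i .$$
Average over $E\subset F$ and apply (13) to each $Y_{e_i}v$:
$$\sum_i(Y_{e_i}Rv)(F)\,e_i=\frac jl\sum_i(Y_{e_i}Rv)(F)\,e_i .$$
Since $j<l$, all these derivatives vanish. As $z$ varies, their directions span the tangent space at $F$. This proves the claim.

Thus $Ru=1$. Then $\|u\|_1=\|Ru\|_1=1=\|u\|_p$, which forces $u=1$.

Finally, let $u$ be a nonzero complex extremizer. Then $|u|$ is an extremizer, so we may assume that $|u|=1$. Equality forces $u(E)=Ru(F)$ for almost every flag $E\subset F$. The lift of $u$ to $SO(N)$ is then invariant under the stabilizers of both members of a fixed flag. These generate $SO(N)$, so $u$ is constant. ∎

**Rubin's conjecture.** Let $R_{j,k}$ be the transform from affine $j$-planes to affine $k$-planes in $\mathbb R^n$, normalized as in [R]. Let $|\zeta|$ be the distance of a plane $\zeta$ from the origin, and let $\zeta_0\subset\mathbb R^{n+1}$ be the linear span of $\zeta+e_{n+1}$.

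By [R, §3.1], the substitution $f(\zeta)=(1+|\zeta|^2)^{-(k+1)/2}u(\zeta_0)$ gives
$$\frac{\|R_{j,k}f\|_{q}}{\|f\|_{p}}=\Omega\,\frac{\|Ru\|_q}{\|u\|_p},\qquad \Omega=\big(|S^j|^{k-n}\,|S^k|^{n-j}\,|S^n|^{j-k}\big)^{1/(n+1)},$$
where $p=(n+1)/(k+1)$ and $q=(n+1)/(j+1)$. Theorem 2 shows that $\|R_{j,k}\|=\Omega$, as conjectured.

Up to a scalar and a left orthogonal factor, every $g\in SL_{n+1}(\mathbb R)$ acts on $\mathbb R^n+e_{n+1}$ as an invertible affine map $M$. The extremizers are therefore
$$f(\zeta)=c\,|M|_\zeta^{-(k+1)}\,(1+|M\zeta|^2)^{-(k+1)/2},$$
where $|M|_\zeta$ is the $j$-dimensional Jacobian of $M$ on $\zeta$. This factor equals $1$ when $j=0$. For $j>0$ it has to be added to the formula proposed in [R].

## 6. Proof of Theorem 3

Take $N=n+m$, $j=m$ and $l=k+m$. Define
$$E_x=\{(xw,w):w\in\mathbb R^m\},\qquad F_{\xi,t}=\{(y,w)\in\mathbb R^n\times\mathbb R^m:\xi'y=tw\}.$$
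These subspaces exhaust $\mathrm{Gr}_j$ and $\mathrm{Gr}_l$ up to null sets. Moreover, $E_x\subset F_{\xi,t}$ exactly when $\xi'x=t$.

Write $\langle x\rangle=\det(I_m+x'x)^{1/2}$. The invariant probability measures on $\mathrm{Gr}_j$, on $\mathrm{Gr}_l$, and on the $j$-subspaces of $F_{\xi,t}$ are, respectively,
$$\frac{\langle x\rangle^{-N}}{z_n}\,dx,\qquad\frac{z_k}{z_n}\langle t\rangle^{-N}\,d_*\xi\,dt,\qquad\frac{\langle t\rangle^m\langle x\rangle^{-l}}{z_k}\,d\omega, \tag{14}$$
where $d\omega$ is Lebesgue measure on the plane $\xi'x=t$.

To obtain these densities, apply the Jacobian formulas of Section 5 to the shears $(y,w)\mapsto(y+xw,w)$, and use $O(n)$-invariance. The constants come from the integral [OR, Appendix A]
$$\int_{M_{a,m}}\langle y\rangle^{-\lambda}dy=\pi^{am/2}\frac{\Gamma_m((\lambda-a)/2)}{\Gamma_m(\lambda/2)},\qquad\lambda>a+m-1 .$$

Set $u(E_x)=\langle x\rangle^lf(x)$. By (14), $Ru(F_{\xi,t})=z_k^{-1}\langle t\rangle^m\hat f(\xi,t)$. Hence
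$$\|u\|_p^p=z_n^{-1}\|f\|_p^p,\qquad\|Ru\|_q^q=z_k^{1-q}z_n^{-1}\|\hat f\|_q^q .$$
Theorem 2 gives the constant $z_k^{1-1/q}z_n^{1/q-1/p}=(z_k^nz_n^{-k})^{1/N}$. It also gives the extremizers
$$f(x)=c\,\det\left(\begin{pmatrix}x\\ I_m\end{pmatrix}'g'g\begin{pmatrix}x\\ I_m\end{pmatrix}\right)^{-l/2}.$$
Completing the square puts these in the stated form.

If $n=m$, then $q=2$. Write $Tf=\hat f$. We have
$$T^*Tf(x)=\int\hat f(\xi,\xi'x)\,d_*\xi=f*\nu_k(x),$$
and $\|T^*T\|_{p\to p'}=\|T\|_{p\to2}^2$. This proves the first inequality in (3), with its sharp constant.

For Schwartz $f$, the Fourier transform of $\hat f(\xi,\cdot)$ at $b$ is $\mathcal Ff(\xi b)$. Plancherel's theorem gives
$$\int|\mathcal Ff|^2d\nu_{m-k}=(2\pi)^{m(m-k)}\|\hat f\|_2^2 .$$
The second inequality and its sharpness follow by density. ∎

## 7. Proof of Theorem 4

We use mixed norms on flag manifolds, as in Cowling [Co]. Inequality (9) plays the part of Minkowski's inequality in Beckner's tensorization argument [Be]. The instance of (9) needed here corresponds to the previously known case $l=N-1$ of Theorem 2.

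By approximation, assume that $f$ is smooth and positive and that $s<1/(N-1)$. Put $p=2/(1+s)$.

Let $T_i(t)$ average a function of a complete flag over its $i$-th subspace, the others being fixed. The weight is proportional to $|\sin|^{t-1}$ of the angle with the original subspace. Lieb's theorem on the circle [L] says that, for $0<t<1$, this operator is a contraction $L^{2/(1+t)}\to L^{2/(1-t)}$ on each fibre.

The operator $A_s$ is the normalized standard intertwining operator for the longest Weyl element, with parameter $s\rho_\Pi$. Its rank-one factorization [K, Chapter VII] is
$$A_s=\mathcal W_2\mathcal W_3\cdots \mathcal W_N,\qquad \mathcal W_n=T_{n-1}\big((n-1)s\big)\cdots T_2(2s)\,T_1(s). \tag{15}$$

Let $3\le n\le N$, and consider flags $E\subset F\subset\mathbb R^n$ of dimensions $n-2$ and $n-1$. Put $t=(n-1)s$, $r=2/(1+t)$ and $T=T_{n-1}(t)$. In mixed norms we write the outer variable first. We claim that, for smooth positive $\varphi(E,F)$,
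$$\|T\varphi\|_{L^{p'}_FL^p_E}\le\|T\varphi\|_{L^2_EL^{r'}_F}\le\|\varphi\|_{L^2_EL^r_F}\le\|\varphi\|_{L^p_FL^{p'}_E}. \tag{16}$$
The middle inequality is Lieb's.

For the other two, let $D,D_E,D_F$ be the entropies of a smooth density $\mu$ and of its two marginals. The Gibbs variational principle, applied twice, gives
$$\log\|\varphi\|_{L_F^{1/b}L_E^{1/a}}=\sup_\mu\Big(\int\mu\log\varphi-aD-(b-a)D_F\Big),$$
and the same formula holds with $E$ and $F$ exchanged. The quantities subtracted for the four norms in (16) are, in order,
$$\tfrac{1+s}2D-sD_F,\qquad\tfrac{1-t}2D+\tfrac t2D_E,\qquad\tfrac{1+t}2D-\tfrac t2D_E,\qquad\tfrac{1-s}2D+sD_F .$$
The first minus the second, and the third minus the fourth, both equal
$$\tfrac s2\big(nD-(n-1)D_E-2D_F\big).$$
This is nonnegative by (9), which proves (16).

We next show by induction on $n\le N$ that, on complete flags in $\mathbb R^n$,
$$\Big\|\,\|\mathcal W_nf\|_{L^p(\text{flags in }V_{n-1})}\Big\|_{L^{p'}(\mathrm{Gr}_{n-1})}\le\|f\|_p . \tag{17}$$
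For $n=2$ this is Lieb's inequality. For $n\ge3$, fix $V_{n-2}=E$ and $V_{n-1}=F$, and let $\varphi(E,F)$ be the $L^p$ norm of $\mathcal W_{n-1}f$ over the flags in $E$.

The induction hypothesis inside each $F$ gives $\|\varphi\|_{L^p_FL^{p'}_E}\le\|f\|_p$. By Minkowski's integral inequality, the $L^p$ norm of $\mathcal W_nf=T\mathcal W_{n-1}f$ over the flags in $E$ is at most $T\varphi(E,F)$. So (16) gives (17).

Finally, by (15), $A_s$ is $\mathcal W_N$ followed by the corresponding operator in dimension $N-1$, acting inside $V_{N-1}$. Induction on the dimension, starting from Lieb's case $N=2$, and (17) give $\|A_sf\|_{p'}\le\|f\|_p$. ∎
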